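\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Rich}{\mathcal{R}}
\newcommand{\Dr}{\mathrm{FlDr}}
\newcommand{\Tr}{\mathrm{TrFl}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\supp}{Supp}
\DeclareMathOperator{\trop}{trop}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\spe}{sp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\conv}{conv}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{intro}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

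\title{Totally Nonnegative Tropical Flags in All Types}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the tropicalization of the totally nonnegative complete flag variety of every semisimple or symmetrizable Kac--Moody group. A height function on the Weyl group comes from a totally nonnegative flag exactly when it induces a subdivision into Bruhat interval polytopes, and this happens exactly when every edge of the subdivision is a cover relation. The last condition defines a totally nonnegative flag Dressian for every Coxeter group. We parametrize this space and prove that it is homeomorphic to the order complex of the Bruhat order. By contrast, we show that in finite type the signs of the generalized Pl\"ucker coordinates detect total nonnegativity only in types $A$ and $C$.
\end{abstract}

\tableofcontents

\section{Introduction}

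Two theories of flag varieties meet in this paper. The first is total positivity, which is now understood uniformly for semisimple and Kac--Moody groups \cite{Lus,Rie,GKL,BH}. The second is tropical geometry, in which a flag over a valued field gives rise to a subdivision of a polytope. In type $A$ the two fit together exactly. The totally nonnegative tropical Grassmannian equals the totally nonnegative Dressian \cite{SW,ALS}. Boretsky proved the same for complete flags \cite{Bor}, and the points of the resulting space are the height functions that induce subdivisions into Bruhat interval polytopes \cite{JLLO,BEW}. We prove that this description of complete flags holds in every type. We also find that it is governed by a structure on the Bruhat order which exists for all Coxeter groups.

Let $W$ be a Coxeter group of finite rank and $\lambda$ a regular dominant weight. A finite set $X\subseteq W$ has a polytope $P(X)=\conv\{u\lambda\mid u\in X\}$. When $X$ is an interval $[v,w]$ in Bruhat order, this is a \textit{Bruhat interval polytope} \cite{KW,TW}. A \textit{height function} is a map $\mu:W\to\R\cup\{\infty\}$ which is finite on a finite nonempty set $X$, its support. It induces a coherent subdivision of $P(X)$, whose cells we regard as subsets of $W$. If $W$ is the Weyl group of $G$, then a flag $x\in G/B$ over a valued field gives a height function $\trop(x)$, by taking the valuations of its coordinates of weights $u\lambda$. Our first main result combines Corollary~\ref{cor:cells}, Theorem~\ref{thm:paths}, Proposition~\ref{prop:ranktwo} and Theorem~\ref{thm:realize}.

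\begin{intro}
Let $G$ be a split semisimple or symmetrizable Kac--Moody group. The following are equivalent for a height function $\mu$ on its Weyl group.
\begin{enumerate}
\item[(a)] Up to a constant, $\mu=\trop(x)$ for a totally nonnegative flag $x$ over the field of real Hahn series.
\item[(b)] Every cell of $\mu$ is a Bruhat interval.
\item[(c)] Every edge of $\mu$ is a cover relation in Bruhat order.
\item[(d)] The support of $\mu$ is a Bruhat interval, and $\mu$ satisfies the rank two relations \eqref{eq:ranktwo} on each two-dimensional face of its polytope.
\end{enumerate}
Conditions (b), (c) and (d) are equivalent for every Coxeter group of finite rank.
\end{intro}

In type $A$, the equivalence of (a) and (b) is due to \cite{Bor,JLLO,BEW}. In finite type and for full support, the functions in (a) are described by the tropical Pl\"ucker relations of Berenstein and Zelevinsky \cite{BZ,Kam}, but the link with subdivisions was open. Boretsky, Dykes and Kamnitzer \cite[Section 1.4]{BDK} name this link as what is needed to carry their work on Mirkovi\'c--Vilonen polytopes beyond type $A$; see Corollary~\ref{cor:MV}. Particular subdivisions of Coxeter permutahedra into Bruhat interval polytopes were constructed in \cite{KSS}. The restriction to complete flags matters, since for partial flags (b) does not imply (a) even in type $A$ \cite{Ola}.

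We call the set of functions satisfying (c), modulo constants, the \textit{totally nonnegative flag Dressian} of $W$. It makes sense for groups such as $H_4$, which have no flag variety. Our second main result, Theorems~\ref{thm:paths} and~\ref{thm:topology}, describes it.

\begin{intro}
Let $v\leq w$ in a Coxeter group of finite rank.
\begin{enumerate}
\item[(a)] Arbitrary real values on a monotone edge path of $P([v,w])$ extend uniquely to a height function with support $[v,w]$ whose cells are all Bruhat intervals.
\item[(b)] The part of the totally nonnegative flag Dressian supported in $[v,w]$ is homeomorphic, by an explicit map, to the order complex of $[v,w]$. Its decomposition by supports is a regular CW complex homeomorphic to a closed ball.
\end{enumerate}
\end{intro}

Part (b) is a tropical counterpart of the regularity theorem of \cite{GKL,BH}. To our knowledge, the identification with the order complex is new even for symmetric groups.

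Boretsky \cite{Bor} and Bloch and Karp \cite{BK} also proved that a complete flag in $\R^n$ is totally nonnegative as soon as its Pl\"ucker coordinates are nonnegative. In \cite{Bor}, this statement and the tropical one have essentially the same proof. In general type they behave differently, as we show in Theorems~\ref{thm:realtest} and~\ref{thm:AC}.

\begin{intro}
Let $G$ be split, semisimple and simply connected. A real flag is totally nonnegative if and only if its generalized Pl\"ucker coordinates are nonnegative and every edge of its moment polytope is a cover relation. The condition on edges can be dropped if and only if every simple factor of $G$ has type $A$ or $C$.
\end{intro}

Generalized Pl\"ucker coordinates are the coordinates of extremal weight. Criteria in types $B$ and $C$ that use all minors of an isotropic flag are given in \cite{BBEG}.

Our method does not use Pl\"ucker relations. We replace $\mu$ by its Legendre transform and restrict it to a single line in a dominant direction. This gives a chain in Bruhat order together with a list of times. The key result, Theorem~\ref{thm:trace}, says that each such \textit{timed chain} comes from exactly one point of the Dressian. We prove it by a continuation argument based on Dyer's theorem on increasing chains \cite{Dye}. We then realize every timed chain using the product structure of Bao and He \cite{BH}. The general plan of finding free data that determine a tropical flag, and then realizing those data, follows \cite{Bor}.

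Section~\ref{sec:flag} defines the spaces we study. Section~\ref{sec:comb} characterizes Bruhat intervals by their edges. Section~\ref{sec:param} parametrizes the Dressian, and Section~\ref{sec:trop} realizes its points. Section~\ref{sec:real} treats real flags. The proof of Theorem~\ref{thm:trace} is postponed to Section~\ref{sec:proof}; it uses only Sections~\ref{sec:flag} and~\ref{sec:comb}.

\section{The Flag Variety}\label{sec:flag}

We first fix notation. Let $W$ be a Coxeter group with finitely many simple reflections $s_i$, length function $\ell$, Bruhat order $\leq$ and cover relation $\lessdot$. It acts on a finite-dimensional real vector space $V$ by $s_i\nu=\nu-\la\alpha_i^\vee,\nu\ra\alpha_i$. We assume that the simple roots $\alpha_i\in V$ are linearly independent, as are the simple coroots $\alpha_i^\vee\in V^*$. The matrix $(\la\alpha_i^\vee,\alpha_j\ra)$ is either $(-2\cos(\pi/m_{ij}))$, where $m_{ij}$ is the order of $s_is_j$, or a symmetrizable generalized Cartan matrix with Weyl group $W$. Let $\Phi^+$ be the set of positive real roots.

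Fix $\lambda\in V$ and $h\in V^*$ with $\la\alpha_i^\vee,\lambda\ra>0$ and $\la h,\alpha_i\ra>0$ for all $i$. If $\beta\in\Phi^+$ and $u<s_\beta u$, then $u\lambda-s_\beta u\lambda$ is a positive multiple of $\beta$. Hence
\begin{equation}\label{eq:monotone}
u<u'\quad\Longrightarrow\quad \la h,u\lambda\ra>\la h,u'\lambda\ra .
\end{equation}
In particular, $h$ has a unique maximum on $W\lambda$, at $\lambda$. Translating by $W$, we see that for a finite set $X\subseteq W$ the points $u\lambda$ with $u\in X$ are distinct vertices of $P(X)=\conv(X\lambda)$.

\subsection{The Totally Nonnegative Flag Variety}

Suppose that $(\la\alpha_i^\vee,\alpha_j\ra)$ is a symmetrizable generalized Cartan matrix. Let $G$ be the corresponding split, simply connected, minimal Kac--Moody group. In finite type this is a semisimple group. Fix a pinning, with torus $T$, Borel subgroups $B=TU^+$ and $B^-=TU^-$, and root homomorphisms $x_i,y_i$. We take $V$ to be the real span of the characters of $T$, and $\lambda$ to be integral. Put $\dot s_i=x_i(-1)y_i(1)x_i(-1)$, and define $\dot u$ using a reduced word for $u$.

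\begin{definition}
The \textbf{totally nonnegative flag variety} is the closure in $(G/B)(\R)$ of the set of flags $y_{i_1}(a_1)\cdots y_{i_m}(a_m)B$ with all $a_j>0$. For $v\leq w$, its intersection with $\Rich_{v,w}=(B^-\dot vB/B)\cap(B\dot wB/B)$ is denoted $\Rich^{>0}_{v,w}$.
\end{definition}

Embed $G/B$ in the projectivization of the irreducible module $L$ of highest weight $\lambda$. The closure of $\Rich_{v,w}$ lies in the projectivization of a finite-dimensional $B$-submodule $L_w$. Let $p_u$ be the coordinate along the one-dimensional weight space of weight $u\lambda$. The \textit{support} of a flag $x$ is $\supp(x)=\{u\mid p_u(x)\neq0\}$. The sets $\mathcal O_u=\{p_u\neq0\}=\dot uU^-B/B$ cover $G/B$, so supports are nonempty.

Let $U_u^\pm=\dot uU^-\dot u^{-1}\cap U^\pm$. The group $U_u^+$ is unipotent of dimension $\ell(u)$. For $x\in\mathcal O_u$, there are unique points $x^{\downarrow}\in B\dot uB/B$ and $x^{\uparrow}\in B^-\dot uB/B$, and a unique $g(x)\in U_u^+$, with
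\begin{equation}\label{eq:factor}
x\in U_u^-x^{\downarrow}\qquad\text{and}\qquad x=g(x)\,x^{\uparrow}.
\end{equation}
The map $g$ is a morphism, and $\Pi_u(x)=(x^\downarrow,x^\uparrow)$ is an isomorphism from $\mathcal O_u$ to $(B\dot uB/B)\times(B^-\dot uB/B)$. Both are defined over $\R$ \cite[Section 3.3]{BH}. Note that $\Pi_u(y)=(y,\dot uB)$ for $y\in B\dot uB/B$.

We use the following results in the generality of Bao and He. For earlier work in finite type, see \cite{Rie,TW,GKL}.

\begin{theorem}[{\cite[Theorems A and B, and Section 3.3]{BH}}]\label{thm:BH}
Let $v\leq u\leq w$.
\begin{enumerate}
\item[(a)] The set $\Rich^{>0}_{v,w}$ is a connected component of $\Rich_{v,w}(\R)$, homeomorphic to $\R^{\ell(w)-\ell(v)}$. Its closure is the union of the $\Rich^{>0}_{v',w'}$ with $v\leq v'\leq w'\leq w$.
\item[(b)] Every flag in $\Rich^{>0}_{v,w}$ has support $[v,w]$.
\item[(c)] The map $\Pi_u$ restricts to a bijection $\Rich^{>0}_{v,w}\to\Rich^{>0}_{v,u}\times\Rich^{>0}_{u,w}$.
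\end{enumerate}
\end{theorem}

\subsection{The Flag Dressian and the Tropical Flag Variety}

The first two definitions apply to every Coxeter group.

\begin{definition}
A \textbf{height function} is a map $\mu:W\to\R\cup\{\infty\}$ whose \textbf{support} $\supp(\mu)=\{u\mid\mu(u)\neq\infty\}$ is finite and nonempty. For $\xi\in V^*$, put
\[
f_\mu(\xi)=\min_{u}\big(\mu(u)+\la\xi,u\lambda\ra\big).
\]
The set $\mu^\xi$ of elements attaining this minimum is a \textbf{cell} of $\mu$. An \textbf{edge} is a cell with two elements.
\end{definition}

The polytopes $P(\mu^\xi)$ form the coherent subdivision of $P(\supp\mu)$ induced by $\mu$. We identify a finite nonempty set $X$ with the height function equal to $0$ on $X$ and $\infty$ elsewhere. Its cells $X^\xi$ are the vertex sets of the faces of $P(X)$, and we call them \textit{faces} of $X$. For $X=\supp(\mu)$, the definition gives
\begin{align}
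\mu^{\xi+\eta}&=(\mu^\xi)^\eta&&\text{for fixed $\xi$ and all $\eta$ near $0$},\label{eq:near}\\
\mu^{\xi+r\eta}&=(\mu|_{X^\eta})^\xi&&\text{for fixed $\xi,\eta$ and all large $r$}.\label{eq:far}
\end{align}

\begin{definition}
The \textbf{totally nonnegative flag Dressian} $\Dr^{\geq0}_W$ is the set of height functions all of whose edges are covers $u\lessdot u'$, taken modulo additive constants. We write $\Dr^{>0}_{v,w}$ for the points with support $[v,w]$, and $\Dr^{\geq0}_{v,w}$ for those with support contained in $[v,w]$.
\end{definition}

Now return to the group $G$. Let $K=\R((t^{\R}))$ be the field of Hahn series, with $t$ a positive infinitesimal. It is real closed, with valuation $\val:K\to\R\cup\{\infty\}$. By Theorem~\ref{thm:BH}(a), the set $\Rich^{>0}_{v,w}$ is semialgebraic, so it has an extension $\Rich^{>0}_{v,w}(K)$. By the Tarski--Seidenberg transfer principle \cite[Chapter 5]{BCR}, parts (b) and (c) of that theorem hold over $K$.

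\begin{definition}
For $x\in\Rich^{>0}_{v,w}(K)$, let $\trop(x)$ be the height function $u\mapsto\val p_u(x)$, which is defined up to a constant. These functions form a set $\Tr^{>0}_{v,w}$. The \textbf{totally nonnegative tropical flag variety} is $\Tr_G^{\geq0}=\bigsqcup_{v\leq w}\Tr^{>0}_{v,w}$.
\end{definition}

\begin{example}\label{ex:hexagon}
Let $W=\mathfrak S_3$ and $\lambda=\alpha_1+\alpha_2$. The polytope $P(W)$ is a hexagon, with vertices $e,s_1,s_1s_2,w_0,s_2s_1,s_2$ in cyclic order. Its only diagonals that are covers are $s_1\lessdot s_2s_1$ and $s_2\lessdot s_1s_2$, and these cross. So $\Dr^{>0}_{e,w_0}$ gives three subdivisions, counting the trivial one. In terms of tropical Pl\"ucker coordinates, $\mu(u)=P_{u(1)}+P_{u(1)u(2)}$. The three subdivisions match the three ways of attaining the minimum in $P_2+P_{13}=\min\{P_1+P_{23},P_3+P_{12}\}$.
\end{example}

\section{Combinatorial Background}\label{sec:comb}

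In this section and the next, $W$ is any Coxeter group of finite rank. We recall Dyer's theorem and use it to recognize Bruhat intervals from their edges.

\subsection{Increasing Chains}

The \textit{label} of a cover $u\lessdot s_\beta u$ is the root $\beta\in\Phi^+$. For $\xi\in V^*$, the line $\xi+\tau h$ meets the hyperplane $\beta^\perp$ at the time
\[
\tau_\xi(\beta)=-\la\xi,\beta\ra/\la h,\beta\ra .
\]
Call $\xi$ \textit{generic} if $\tau_\xi$ is injective on $\Phi^+$. This excludes countably many hyperplanes, each containing $h$. If a root is a positive combination of two positive roots, then its time is a weighted average of their times. Thus, for generic $\xi$, ordering $\Phi^+$ by time gives a reflection order in the sense of Dyer.

\begin{theorem}[{\cite[Proposition 4.3]{Dye}}]\label{thm:dyer}
Let $\xi$ be generic and $v\leq w$. There is a unique chain $v=c_0\lessdot\cdots\lessdot c_d=w$ whose labels $\beta_1,\ldots,\beta_d$ satisfy $\tau_\xi(\beta_1)<\cdots<\tau_\xi(\beta_d)$.
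\end{theorem}

We call it the \textit{$\xi$-increasing chain} of $[v,w]$. It can be read off from the polytope.

\begin{lemma}\label{lem:shadow}
Let $\xi$ be generic.
\begin{enumerate}
\item[(a)] In the notation of Theorem~\ref{thm:dyer}, put $\sigma_k=\tau_\xi(\beta_k)$, $\sigma_0=-\infty$ and $\sigma_{d+1}=\infty$. Then for all $\tau\in\R$,
\[
[v,w]^{\xi+\tau h}=\{c_k\mid\sigma_k\leq\tau\leq\sigma_{k+1}\}.
\]
\item[(b)] Let $X\subseteq W$ be finite and nonempty. Suppose that, for every $\tau$, all edges of $X^{\xi+\tau h}$ are covers. Then there are $x\leq y$ such that $X^{\xi+\tau h}=[x,y]^{\xi+\tau h}$ for all $\tau$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $u\in[v,w]^{\xi+\tau h}$. Let $\beta$ be the last label of the increasing chain of $[v,u]$, and $\beta'$ the first label of the increasing chain of $[u,w]$, when these exist. Since $u$ minimizes $\xi+\tau h$, comparing it with its two neighbors gives
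\[
\la\xi+\tau h,\beta\ra\geq0\geq\la\xi+\tau h,\beta'\ra .
\]
That is, $\tau_\xi(\beta)\leq\tau\leq\tau_\xi(\beta')$. Moreover $\beta\neq\beta'$, because $s_\beta u<u<s_{\beta'}u$. The concatenation of the two chains is therefore increasing. By uniqueness, $u=c_k$ for some $k$, and $\sigma_k\leq\tau\leq\sigma_{k+1}$. This proves one inclusion. If $\tau$ is not one of the $\sigma_k$, the right side has one element, so equality holds. The remaining cases follow by continuity.

(b) Each edge of $X^{\xi+\tau h}$ is parallel to a positive root on which $\xi+\tau h$ vanishes, and there is at most one such root. So this face is either a single element, or a cover whose label has time $\tau$. As $\tau$ increases, the minimizer changes finitely many times. By \eqref{eq:monotone}, each change moves up a cover. The minimizers therefore form the $\xi$-increasing chain of some interval $[x,y]$, and (a) applies.
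\end{proof}

\subsection{Edges of Bruhat Interval Polytopes}

Coxeter matroids are characterized by having all edges parallel to roots \cite{GS}. The next theorem is the totally nonnegative version. Its forward implication is known \cite{TW,CDM,BG}. In type $A$, a criterion using faces of dimension at most two appears in \cite{BEW}.

\begin{theorem}\label{thm:edges}
A finite nonempty set $X\subseteq W$ is a Bruhat interval if and only if every edge of $X$ is a cover.
\end{theorem}

\begin{proof}
Let $\{u,u'\}$ be an edge of $[v,w]$. The statement does not involve $h$, so we may choose $h$ with $\la h,u\lambda-u'\lambda\ra\neq0$. The $\eta$ with $[v,w]^\eta=\{u,u'\}$ form a nonempty open subset of the hyperplane $(u\lambda-u'\lambda)^\perp$. Adding $\R h$ gives an open subset of $V^*$, which contains a generic point. By Lemma~\ref{lem:shadow}(a), the edge is a cover.

Conversely, suppose that every edge of $X$ is a cover. By \eqref{eq:monotone}, $h$ is not constant on any edge, so $X^{-h}=\{v\}$ and $X^h=\{w\}$ for some $v$ and $w$. Apply Lemma~\ref{lem:shadow}(b) to any generic $\xi$. Letting $\tau\to\mp\infty$ shows that $x=v$ and $y=w$, so $X^\xi=[v,w]^\xi$. Each element of $X$ or of $[v,w]$ is the unique minimizer on that set for a nonempty open set of $\xi$. Hence $X=[v,w]$.
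\end{proof}

\begin{cor}\label{cor:cells}
A height function lies in $\Dr_W^{\geq0}$ if and only if all of its cells are Bruhat intervals. In this case its support is a Bruhat interval, and its restriction to any face of the support lies in $\Dr^{\geq0}_W$.
\end{cor}

\begin{proof}
By \eqref{eq:near}, the edges of a cell of $\mu$ are edges of $\mu$. By \eqref{eq:far}, so are the edges of the restriction of $\mu$ to a face of its support, and in particular the edges of the support. Now apply Theorem~\ref{thm:edges}, noting that an interval with two elements is a cover.
\end{proof}

\section{Parametrization of the Totally Nonnegative Flag Dressian}\label{sec:param}

\subsection{Timed Chains}

\begin{definition}
A \textbf{timed chain} from $v$ to $w$ is a chain $v=u_0<u_1<\cdots<u_k=w$, not necessarily saturated, together with real numbers $\tau_1<\cdots<\tau_k$. We call $\tau_j$ the time of the step $u_{j-1}<u_j$.
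\end{definition}

These resemble Lakshmibai--Seshadri paths \cite{Lit} with no integrality conditions.

Let $\mu$ be a height function with $\{v,w\}\subseteq\supp(\mu)\subseteq[v,w]$, and suppose that its cells on the line $\xi+\R h$ are Bruhat intervals. Let $\tau_1<\cdots<\tau_k$ be the breakpoints of the concave piecewise linear function $\tau\mapsto f_\mu(\xi+\tau h)$. Away from the breakpoints, $h$ is constant on the cell, so by \eqref{eq:monotone} the cell is a single element. Let $u_0,\ldots,u_k$ be these elements in order of time. Then $u_0=v$ and $u_k=w$. The cell at time $\tau_j$ is an interval on which $u_{j-1}$ maximizes $h$ and $u_j$ minimizes $h$, so
\[
\mu^{\xi+\tau_jh}=[u_{j-1},u_j].
\]

\begin{definition}
The resulting timed chain is the \textbf{trace} $\tr_\xi(\mu)$.
\end{definition}

The following theorem underlies the rest of the paper. It is proved in Section~\ref{sec:proof}.

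\begin{theorem}\label{thm:trace}
For every $\xi\in V^*$ and $v\leq w$, the map $\tr_\xi$ is a bijection from $\Dr^{>0}_{v,w}$ to the set of timed chains from $v$ to $w$.
\end{theorem}

\begin{example}
We continue Example~\ref{ex:hexagon}, with $\la h,\alpha_i\ra=1$ and $\xi=0$. Take the chain $e<s_1<s_2s_1<w_0$ with times $-1,0,1$. Consecutive elements must tie at these times, so up to a constant $\mu(s_1)=\mu(s_2s_1)=0$ and $\mu(e)=\mu(w_0)=1$. The diagonal $\{s_1,s_2s_1\}$ is an edge, so $\mu$ is affine on each of $[e,s_2s_1]$ and $[s_1,w_0]$. This forces $\mu(s_2)=\mu(s_1s_2)=1$.
\end{example}

\subsection{Determining the Remaining Coordinates}

A \textit{monotone path} of $[v,w]$ is a saturated chain from $v$ to $w$ whose steps are edges of $[v,w]$. By Theorem~\ref{thm:edges}, these are the edge paths from $v$ to $w$ along which $h$ decreases. By Lemma~\ref{lem:shadow}(a), increasing chains are monotone paths, and every element of $[v,w]$ lies on one. Monotone paths play the part of the extremal Pl\"ucker coordinates in \cite{Bor}.

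\begin{theorem}\label{thm:paths}
Let $v\leq w$.
\begin{enumerate}
\item[(a)] For every monotone path $\pi$, restriction to $\pi$ is a bijection $\Dr^{>0}_{v,w}\to\R^\pi/\R\cong\R^{\ell(w)-\ell(v)}$.
\item[(b)] A height function with support $[v,w]$ lies in $\Dr_W^{\geq0}$ if and only if its restriction to every two-dimensional face of $[v,w]$ does.
\end{enumerate}
\end{theorem}

\begin{proof}
We first prove (a) when $\pi=(c_k)$ is the $\xi$-increasing chain. For $u\in[v,w]\setminus\pi$, the function
\[
\sigma\mapsto\la\xi+\sigma h,u\lambda\ra-f_{[v,w]}(\xi+\sigma h)
\]
is positive by Lemma~\ref{lem:shadow}(a), and tends to $\infty$ in both directions. So it has a positive lower bound. Given $\mu\in\Dr^{>0}_{v,w}$, it follows that for large $r$ no cell of $\mu$ on the line $r\xi+\R h$ contains $u$. On the other hand, each $\{c_k\}$ is such a cell for large $r$, by \eqref{eq:far}. Hence $\tr_{r\xi}(\mu)$ has chain $\pi$. Its times are those at which consecutive elements tie, namely
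\begin{equation}\label{eq:times}
\tau_k=r\,\tau_\xi(\beta_k)+\frac{\mu(c_k)-\mu(c_{k-1})}{\la h,c_{k-1}\lambda-c_k\lambda\ra}.
\end{equation}
Two points that agree on $\pi$ thus have the same trace for large $r$, and are equal by Theorem~\ref{thm:trace}. Conversely, for any prescribed values on $\pi$, the numbers \eqref{eq:times} increase with $k$ once $r$ is large. Theorem~\ref{thm:trace} gives a point with this trace, and \eqref{eq:times} shows that it has the prescribed values up to a constant.

Next let $F$ be a two-dimensional face of $[v,w]$. It is an interval by Theorem~\ref{thm:edges}, and its boundary consists of two monotone paths of the same length, which is at least two. Each of them is an increasing chain: choose a generic $\xi$ for which $F^\xi$ is an inner vertex of that path. By the first paragraph, the points of the Dressian with support $F$ give a bijection between functions on one boundary path and functions on the other. This bijection preserves the values at the two ends.

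Consequently, if monotone paths $\pi$ and $\pi'$ differ by a flip across $F$, there is a bijection $\R^\pi\to\R^{\pi'}$ which sends $\mu|_\pi$ to $\mu|_{\pi'}$ whenever $\mu|_F\in\Dr^{\geq0}_W$. For any polytope and any linear functional that is nonconstant on each edge, all monotone paths are connected by flips across two-dimensional faces \cite{BKS,AER}. This proves (a) in general.

For (b), necessity is in Corollary~\ref{cor:cells}. Suppose that $\mu$ satisfies the condition, and choose $\mu'\in\Dr^{>0}_{v,w}$ agreeing with $\mu$ on one monotone path. By the previous paragraph, they agree on every monotone path. So $\mu=\mu'$.
\end{proof}

We now turn the condition on a two-dimensional face $F$ into equations. Let $a_0,\ldots,a_m$ and $b_0,\ldots,b_m$ be its boundary paths, with $a_0=b_0$ and $a_m=b_m$. For $0<k<m$, let $\varphi_k$ be a nonzero affine function on the plane of $P(F)$ which vanishes at $a_k$ and $b_k$. Given $\mu:F\to\R$, subtract an affine function to obtain $\mu_k$ with $\mu_k(a_k)=\mu_k(b_k)=0$. The \textit{rank two relations} are
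\begin{equation}\label{eq:ranktwo}
\min_{\substack{u\in F\\ \ell(u)<\ell(a_k)}}\frac{\mu_k(u)}{|\varphi_k(u)|}\;+\;\min_{\substack{u\in F\\ \ell(u)>\ell(a_k)}}\frac{\mu_k(u)}{|\varphi_k(u)|}\;=\;0\qquad(0<k<m).
\end{equation}

\begin{proposition}\label{prop:ranktwo}
A function $\mu:F\to\R$ lies in $\Dr^{\geq0}_W$ if and only if it satisfies \eqref{eq:ranktwo}.
\end{proposition}

\begin{proof}
The chord $a_kb_k$ separates the shorter elements of $F$ from the longer ones. Take $\varphi_k$ positive on the longer ones, and let $A$ and $A'$ be the two minima in \eqref{eq:ranktwo}. The cells containing both $a_k$ and $b_k$ are the zero sets of the nonnegative functions $\mu_k-c\varphi_k$. Such a function is nonnegative exactly when $-A\leq c\leq A'$.

If $A+A'>0$, then $\{a_k,b_k\}$ is an edge, and it is not a cover. If $A+A'<0$, then no cell contains the chord, so some edge crosses it. The ends of that edge differ in length by at least two.

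If $A+A'=0$ for every $k$, then each chord is a diagonal of a two-dimensional cell. It is neither an edge nor crossed by one, so the ends of every edge differ in length by exactly one. Any two such elements of $F$ form a cover, because $F$ is an interval and Bruhat intervals of length two have two middle elements.
\end{proof}

\subsection{The Order Complex}

Normalize height functions to have minimum $0$. This realizes $\Dr^{\geq0}_{v,w}$ as a subspace of the compact space $[0,\infty]^{[v,w]}$. The \textit{order complex} $\Delta_{v,w}$ is the space of probability measures on $[v,w]$ supported on a chain. Fix $\xi\in V^*$, let $\gamma$ be the standard Gaussian measure on $\R$, and define
\[
\Theta(\mu)(u)=\gamma\big(\{\tau\mid\mu^{\xi+\tau h}=\{u\}\}\big).
\]

\begin{theorem}\label{thm:topology}
The map $\Theta:\Dr^{\geq0}_{v,w}\to\Delta_{v,w}$ is a homeomorphism. The sets $\Dr^{>0}_{v',w'}$ with $v\leq v'\leq w'\leq w$ are the open cells of a regular CW structure, and $\Dr^{\geq0}_{v,w}$ is a closed ball of dimension $\ell(w)-\ell(v)$.
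\end{theorem}

\begin{proof}
We first show that $\Dr^{\geq0}_{v,w}$ is compact. Let its points $\mu_n$ converge to $\mu$, and let $\mu^\eta=\{u,u'\}$ be an edge. Choose $\eta_n\to\eta$ such that $u$ and $u'$ tie for $\mu_n$ at $\eta_n$. Then $\mu_n^{\eta_n}=\{u,u'\}$ for large $n$, so this pair is a cover.

If $\mu^{\xi+\tau h}=\{u\}$, then the same holds for $\mu_n$ when $n$ is large. This applies to all but finitely many $\tau$, so $\Theta$ is continuous by dominated convergence. Under $\gamma$, timed chains from $v'$ to $w'$ correspond bijectively to probability measures whose support is a chain from $v'$ to $w'$. So $\Theta$ is bijective by Corollary~\ref{cor:cells} and Theorem~\ref{thm:trace}, and is therefore a homeomorphism.

Let $d=\ell(w')-\ell(v')\geq1$. The order complex of the open interval $(v',w')$ is a sphere of dimension $d-2$ \cite{BW}. Its join with the segment $\{v',w'\}$ is $\Delta_{v',w'}$. This is a $d$-ball, whose interior consists of the measures positive at both $v'$ and $w'$. The interior is $\Theta(\Dr^{>0}_{v',w'})$, and the boundary is the union of the cells of proper subintervals.
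\end{proof}

An interval $[x,y]$ is \textit{toric} if $\dim P([x,y])=\ell(y)-\ell(x)$.

\begin{cor}
Every coherent subdivision of $P([v,w])$ into Bruhat interval polytopes has a coherent refinement whose cells are toric Bruhat intervals.
\end{cor}

\begin{proof}
It suffices to find a proper refinement in the Dressian when some cell $[x,y]=\mu^\xi$ is not toric. Affine functions modulo constants form a vector space of dimension $\dim P([x,y])$ inside $\Dr^{>0}_{x,y}$. So Theorem~\ref{thm:paths}(a) gives a point $\nu\in\Dr^{>0}_{x,y}$ which is not affine. In $\tr_\xi(\mu)$, replace the step $x<y$, which has time $0$, by $\tr_0(\epsilon\nu)$. For small $\epsilon>0$ the result is a timed chain, hence equals $\tr_\xi(\mu_\epsilon)$ for some $\mu_\epsilon\in\Dr^{>0}_{v,w}$.

By Theorem~\ref{thm:topology}, $\mu_\epsilon\to\mu$, so the subdivision of $\mu_\epsilon$ refines that of $\mu$ for small $\epsilon$. The restriction of $\mu_\epsilon$ to $[x,y]$ has the same trace along $\xi$ as $u\mapsto\epsilon\nu(u)-\la\xi,u\lambda\ra$. If this restriction were affine, Theorem~\ref{thm:trace} would force $\nu$ to be affine. So the refinement is proper.
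\end{proof}

\section{The Totally Nonnegative Flag Variety and its Tropicalization}\label{sec:trop}

In this section $W$ is the Weyl group of $G$. We show that tropical flags lie in the Dressian, and then build a flag with any given trace.

\subsection{Specialization}

A $K$-point $x$ of a projective space has a \textit{specialization} $\spe(x)$: scale its coordinates to have minimal valuation $0$ and set $t=0$. The $K$-points of a closed semialgebraic set specialize into that set. Specialization commutes with any real morphism that is defined near the specialized point.

For $\xi\in V^*$, let $t^\xi\in T(K)$ act on the weight space of weight $\nu$ by $t^{\la\xi,\nu\ra}$. The identity component of $T(\R)$ preserves the connected component $\Rich^{>0}_{v,w}$, so by transfer $t^\xi$ preserves $\Rich^{>0}_{v,w}(K)$.

\begin{lemma}\label{lem:special}
For $x\in\Rich^{>0}_{v,w}(K)$ we have $\trop(x)^\xi=\supp(\spe(t^\xi x))$. Consequently $\Tr^{>0}_{v,w}\subseteq\Dr^{>0}_{v,w}$.
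\end{lemma}

\begin{proof}
The flag $\spe(t^\xi x)$ lies in the closure of $\Rich^{>0}_{v,w}$, so its support is a Bruhat interval by Theorem~\ref{thm:BH}. As the support is nonempty, the least valuation of any coordinate of $t^\xi x$ is attained by some $p_u$. The support is then the set of $u$ minimizing $\val p_u(t^\xi x)=\val p_u(x)+\la\xi,u\lambda\ra$.
\end{proof}

\subsection{Realizing a Timed Chain}

\begin{theorem}\label{thm:realize}
For all $v\leq w$ we have $\Tr^{>0}_{v,w}=\Dr^{>0}_{v,w}$. Hence $\Tr_G^{\geq0}=\Dr^{\geq0}_W$.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:special} and Theorem~\ref{thm:trace}, it suffices to show that each timed chain $(u_0<\cdots<u_k;\ \tau_1<\cdots<\tau_k)$ from $v$ to $w$ equals $\tr_0(\trop(x))$ for some $x\in\Rich^{>0}_{v,w}(K)$. We use induction on $k$, the case $k=0$ being trivial. Acting by $t^{\sigma h}$ shifts all times by $-\sigma$, so we may assume that $\tau_1=0$.

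Put $u=u_1$, and choose a real point $y\in\Rich^{>0}_{v,u}$. By induction, choose $z\in\Rich^{>0}_{u,w}(K)$ with trace $(u_1<\cdots<u_k;\ \tau_2<\cdots<\tau_k)$. All of these times are positive, so $\trop(z)^0=\{u\}$. By Lemma~\ref{lem:special}, $\spe(z)=\dot uB$. Using Theorem~\ref{thm:BH}(c), define
\[
x=\Pi_u^{-1}(y,z)\in\Rich^{>0}_{v,w}(K).
\]
Then $\spe(x)=\Pi_u^{-1}(y,\dot uB)=y$. Thus $\trop(x)^0=[v,u]$, so the trace of $\trop(x)$ begins with the step $v<u$ at time $0$.

By \eqref{eq:factor}, we have $x=gz$ with $g=g(x)\in U_u^+(K)$. Since $\spe(x)\in\mathcal O_u$, the matrix entries of $g$ in a real weight basis of $L_w$ have nonnegative valuation. The operator $g-1$ strictly raises weights. So for $\tau>0$, all entries of $t^{\tau h}gt^{-\tau h}-1$ have positive valuation, and
\[
\spe(t^{\tau h}x)=\spe\big((t^{\tau h}gt^{-\tau h})\,t^{\tau h}z\big)=\spe(t^{\tau h}z).
\]
By Lemma~\ref{lem:special}, the traces of $\trop(x)$ and $\trop(z)$ agree at positive times. This completes the induction. The last statement follows from Corollary~\ref{cor:cells}.
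\end{proof}

\subsection{Mirkovi\'c--Vilonen Polytopes}

From here to the end of Section~\ref{sec:real}, $G$ is semisimple. Let $\omega_i$ be the fundamental weights, and $\mathbf v_i$ a highest weight vector of weight $\omega_i$. The \textit{generalized Pl\"ucker coordinate} $p_{u\omega_i}(gB)$ is the coefficient of $\dot u\mathbf v_i$ in $g\mathbf v_i$. For each $i$, these coordinates are defined up to a common scalar. We may take $p_u=\prod_ip_{u\omega_i}^{\la\alpha_i^\vee,\lambda\ra}$.

If $u\in\trop(x)^\xi$, then every $p_{u\omega_i}$ is nonzero at $\spe(t^\xi x)$ by Lemma~\ref{lem:special}. Therefore, for each $i$,
\begin{equation}\label{eq:minkowski}
\val p_{u\omega_i}(x)+\la\xi,u\omega_i\ra\quad\text{is constant for }u\in\trop(x)^\xi .
\end{equation}
The edges of $\trop(x)$ connect its support. So $\trop(x)$ determines the valuations of all $p_{u\omega_i}(x)$ with $u\in\supp(x)$, up to one constant for each $i$. In particular, passing from the tropical Pl\"ucker vectors of \cite{Bor} to height functions loses no information.

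Take $\lambda=\rho=\sum_i\omega_i$. A collection of real numbers $M=(M_{u\omega_i})$, indexed by $\bigcup_iW\omega_i$, defines a height function $\mu_M(u)=\sum_iM_{u\omega_i}$. It also defines points $m_u\in V^*$ by $\la m_u,u\omega_i\ra=M_{u\omega_i}$. Following \cite{BDK}, an interval $I$ is \textit{active} if there are $\kappa,\nu\in V^*$ such that $m_u=u\kappa+\nu$ for $u\in I$, and $\la m_u-u\kappa-\nu,u\rho\ra>0$ for $u\notin I$.

We use one fact about the \textit{tropical Pl\"ucker relations} \cite{BZ,Kam}. Their solutions are the collections $(\val p_{u\omega_i}(x))$ with $x\in\Rich^{>0}_{e,w_0}(K)$, up to a constant for each $i$. Indeed, they tropicalize subtraction-free identities which express all generalized Pl\"ucker coordinates through those attached to one reduced word of $w_0$, and the latter take arbitrary positive values. Mirkovi\'c--Vilonen polytopes are the polytopes $\conv\{m_u\}$ for the integral solutions that satisfy the edge inequalities \cite{Kam}. The following extends \cite[Theorems 1.2 and 4.4]{BDK} to all finite types.

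\begin{cor}\label{cor:MV}
The collection $M$ satisfies the tropical Pl\"ucker relations if and only if every cell of $\mu_M$ is a Bruhat interval. In this case the cells of $\mu_M$ are exactly the active intervals.
\end{cor}

\begin{proof}
We have $\mu_M(us_i)-\mu_M(u)=M_{us_i\omega_i}-M_{u\omega_i}$, so $\mu_M$ determines $M$ up to a constant for each $i$. The first claim is then Theorem~\ref{thm:realize} for $[e,w_0]$. Since
\[
\la m_u-u\kappa-\nu,u\rho\ra=\mu_M(u)-\la\nu,u\rho\ra-\la\kappa,\rho\ra,
\]
an active interval equals the cell $\mu_M^{-\nu}$. Conversely, \eqref{eq:minkowski} says that $\kappa=u^{-1}(m_u-\nu)$ is the same for all $u\in\mu_M^{-\nu}$. The displayed identity then shows that this cell is active.
\end{proof}

\section{Flags with Nonnegative Pl\"ucker Coordinates}\label{sec:real}

A real flag is \textit{Pl\"ucker nonnegative} if, for each $i$, its nonzero coordinates $p_{u\omega_i}$ have the same sign. Totally nonnegative flags have this property \cite{BZ}. In this section we study the converse.

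For a real flag $x$ and $\eta\in V^*$, let $x^\eta=\lim_{\epsilon\to0^+}\epsilon^\eta x$. As in Lemma~\ref{lem:special}, $\supp(x^\eta)=\supp(x)^\eta$. For $u,u'\in\supp(x^\eta)$, the ratios $p_{u'\omega_i}/p_{u\omega_i}$ agree at $x$ and $x^\eta$. If $x$ is Pl\"ucker nonnegative, so is $x^\eta$.

We recall the torus orbits of dimension at most one \cite{GS}. A flag with support $\{u\}$ equals $\dot uB$. A flag whose support has two elements has support $\{u<s_\beta u\}$, and lies on the projective line $\overline{U_{-\beta}\dot uB/B}$. The root subgroup $U_{-\beta}$ fixes the point with support $\{s_\beta u\}$ and acts simply transitively on the rest of the line. In a linear coordinate $z$ on $U_{-\beta}$, the ratio $p_{s_\beta u\omega_i}/p_{u\omega_i}$ is a nonzero constant times $z^{\la\beta^\vee,u\omega_i\ra}$. One of these exponents is odd, since coroots are primitive in the coroot lattice. Thus
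\begin{equation}\label{eq:curve}
\text{a Pl\"ucker nonnegative flag with support $\{u,s_\beta u\}$ is determined by $|p_{s_\beta u}/p_u|$.}
\end{equation}

\subsection{A Test for Total Nonnegativity}

The uniqueness argument in the next proof is modeled on Deodhar's decomposition \cite{Deo}.

\begin{theorem}\label{thm:realtest}
A real flag is totally nonnegative if and only if it is Pl\"ucker nonnegative and every edge of its support is a cover.
\end{theorem}

\begin{proof}
Necessity follows from Theorems~\ref{thm:BH} and~\ref{thm:edges}. For sufficiency, Theorem~\ref{thm:edges} reduces us to showing that the set $S$ of Pl\"ucker nonnegative flags with support $[v,w]$ equals its subset $\Rich^{>0}_{v,w}$. Fix a generic $\xi$, with increasing chain $c_0\lessdot\cdots\lessdot c_d$, and put
\[
\psi:S\to\R^d_{>0},\qquad\psi(x)=\big(|p_{c_j}(x)/p_{c_{j-1}}(x)|\big)_{j=1}^d .
\]
It is enough to show that $\psi$ is injective on $S$ and surjective on $\Rich^{>0}_{v,w}$.

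List all positive roots as $\gamma_1,\ldots,\gamma_N$ in order of time, and put $\eta_k=\xi+\tau_\xi(\gamma_k)h$. Let $Y_k$ be the real group generated by the $U_{-\gamma_j}$ with $j\geq k$. Conjugation by $\epsilon^{\eta_k}$ fixes $U_{-\gamma_k}$ and contracts $Y_{k+1}$ as $\epsilon\to0$. In the limit we obtain a homomorphism $q_k:Y_k\to U_{-\gamma_k}$ with kernel $Y_{k+1}$, and
\begin{equation}\label{eq:limit}
(gx)^{\eta_k}=q_k(g)\,x^{\eta_k}\qquad\text{for }g\in Y_k .
\end{equation}
Let $x\in S$. By Lemma~\ref{lem:shadow}(a), the support of $x^{\eta_k}$ is a single element or a cover with label $\gamma_k$. Call $k$ a \textit{descent} if this support is $\{u\}$ with $s_{\gamma_k}u<u$. If $k$ is not a descent, then $x^{\eta_k}$ has trivial stabilizer in $U_{-\gamma_k}$.

We claim that there are exactly $\ell(v)$ descents. For $\tau$ not the time of a root, write $[v,w]^{\xi+\tau h}=\{u\}$. Let $\Psi$ be the set of roots on which $\xi+\tau h$ is negative, and let $n(\tau)$ count the $\gamma\in\Psi$ with $u^{-1}\gamma<0$. This number starts at $\ell(v)$ and ends at $N-\ell(w)$. When $\tau$ passes the time of $\gamma_k$, the set $\Psi$ changes to $s_{\gamma_k}\Psi=(\Psi\setminus\{\gamma_k\})\cup\{-\gamma_k\}$. At the $d$ steps where $u$ changes to $s_{\gamma_k}u$, the number $n(\tau)$ is unchanged. It drops by one at each descent, and rises by one at every other step. If there are $D$ descents, then $N-\ell(w)-\ell(v)=N-d-2D$, which gives $D=\ell(v)$.

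Since $x^{-h}=\dot vB$ for every $x\in S$, the set $S$ lies in the single orbit $Y_1\dot vB/B$. So the stabilizer $Z$ of $x$ in $Y_1$ has dimension $\ell(v)$. Hence $q_k(Z\cap Y_k)=U_{-\gamma_k}$ for exactly $\ell(v)$ indices $k$. By \eqref{eq:limit}, each of these indices is a descent. So they are all of the descents.

Now let $y\in S$ satisfy $\psi(y)=\psi(x)$. By \eqref{eq:curve}, $y^{\eta_k}=x^{\eta_k}$ for all $k$. Suppose that $y=gx$ with $g\in Y_k$, as we know for $k=1$. By \eqref{eq:limit}, $q_k(g)$ fixes $x^{\eta_k}$. If $k$ is not a descent, then $q_k(g)=1$. If it is a descent, we can arrange $q_k(g)=1$ by multiplying $g$ on the right by an element of $Z\cap Y_k$. In both cases $y\in Y_{k+1}x$. By induction $y=x$, so $\psi$ is injective.

By invariance of domain and Theorem~\ref{thm:BH}(a), the set $\psi(\Rich^{>0}_{v,w})$ is open. Let $a\in\R^d_{>0}$ lie in its closure. By transfer, there is $x\in\Rich^{>0}_{v,w}(K)$ with $|\psi(x)_j-a_j|<t$ for all $j$. Then $\trop(x)$ is constant on the chain $(c_j)$. By Lemma~\ref{lem:special} and Theorem~\ref{thm:paths}(a), it is constant on $[v,w]$. So the totally nonnegative flag $\spe(x)$ has support $[v,w]$, and $\psi(\spe(x))=a$. The image is therefore also closed, and equals $\R^d_{>0}$.
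\end{proof}

\subsection{The Types in Which Signs Suffice}

\begin{theorem}\label{thm:AC}
Every Pl\"ucker nonnegative flag in $G/B$ is totally nonnegative if and only if every simple factor of $G$ has type $A$ or $C$, where $B_2=C_2$.
\end{theorem}

\begin{proof}
We may assume that $G$ is simple. Type $A$ is the theorem of \cite{Bor,BK}.

Let $G=\mathrm{Sp}_{2n}$. Write $\bar a=2n+1-a$, and use the form with $(e_a,e_{\bar a})=(-1)^a$ and the pinning of \cite[Sections 2 and 3]{BBEG}. Then $W$ consists of the $u\in\mathfrak S_{2n}$ with $u(\bar a)=\overline{u(a)}$. The generalized Pl\"ucker coordinates are the usual minors $P_{u[k]}$ for $k\leq n$, where $u[k]=\{u(1),\ldots,u(k)\}$. The length is given by
\begin{equation}\label{eq:length}
2\ell(u)=\mathrm{inv}(u)+\#\{c\leq n\mid u(c)>n\}.
\end{equation}
By Theorem~\ref{thm:realtest}, and by passing to limits $x^\eta$, it suffices to show that if a Pl\"ucker nonnegative flag has support $\{u<u'\}$, then $\ell(u')=\ell(u)+1$.

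We have $u'=u\,(a\ b)(\bar b\ \bar a)$ with $a<b<\bar a$, or $u'=u\,(a\ b)$ with $a<b=\bar a$. In both cases $u(a)<u(b)$. Let $J$ be the set of integers strictly between $u(a)$ and $u(b)$. The flag is given by the columns $e_{u(c)}$, except that column $a$ is $e_{u(a)}+ze_{u(b)}$ with $z\neq0$ and, if $b\neq\bar a$, column $\bar b$ is $e_{u(\bar b)}+z'e_{u(\bar a)}$. Isotropy gives $z'=(-1)^{|J|}z$. All of the ratios $r_k=P_{u'[k]}/P_{u[k]}$ with $k\leq n$ are positive.

First suppose that $b\leq n$ or $b=\bar a$. For $a\leq k<\min(b,n+1)$, we have $r_k=(-1)^{|u[k]\cap J|}z$. So no $c$ with $a<c<\min(b,n+1)$ has $u(c)\in J$. If $b=\bar a$, then $J=\bar J$, and by symmetry the same holds for all $a<c<b$. Now \eqref{eq:length} gives $\ell(u')=\ell(u)+1$.

Otherwise $a<\bar b\leq n<b$. The same formula for $r_k$ holds for $a\leq k<\bar b$. For $\bar b\leq k\leq n$,
\[
r_k=(-1)^{|u[k]\cap J|+|u[k]\cap\bar J|+|\{u(a),u(b)\}\cap\bar J|+|J|}\,z^2 .
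\]
The set $u[n]$ contains one element of each pair $\{j,\bar j\}$, so $|u[n]\cap J|+|u[n]\cap\bar J|=|J|$. If $u(a)\leq n<u(b)$, then exactly one of $u(a),u(b)$ lies in $\bar J$, and $r_n<0$. So $u(a)$ and $u(b)$ lie in the same half of $\{1,\ldots,2n\}$. That half contains $J$, while the other contains $\bar J$ and $u(\bar b)$. Comparing consecutive $r_k$ shows that $u(c)\notin J$ for $a<c<\bar b$, and that $u(c)\notin J\cup\bar J$ for $\bar b<c\leq n$. Hence $u(c)\notin J$ for all $a<c<b$. Each of the two transpositions then adds one inversion, and the last term of \eqref{eq:length} is unchanged. Again $\ell(u')=\ell(u)+1$.

For the other types we give counterexamples. Let $q=s_{i_1}\cdots s_{i_m}$ with $m\geq1$, and let $\beta=q\alpha_j$ be such that $s_\beta=qs_jq^{-1}$ has length $2m+1$. Since $\dot s_i^2=\alpha_i^\vee(-1)$, we have
\[
\dot s_\beta=\dot q\dot s_j\dot q^{-1}\,\delta(-1),\qquad\text{where}\quad\delta=\sum_{k=1}^ms_{i_1}\cdots s_{i_{k-1}}\alpha_{i_k}^\vee .
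\]
The vector $\dot qy_j(z)\dot q^{-1}\mathbf v_i$ has weights in the $\beta$-string from $\omega_i$ to $s_\beta\omega_i$, and only the two ends are extremal. Its components there are $\mathbf v_i$ and $z^{\la\beta^\vee,\omega_i\ra}\dot q\dot s_j\dot q^{-1}\mathbf v_i$. So the nonzero generalized Pl\"ucker coordinates of $x=\dot qy_j(-1)\dot q^{-1}B$ are
\[
p_{\omega_i}=1\qquad\text{and}\qquad p_{s_\beta\omega_i}=(-1)^{\la\delta+\beta^\vee,\,\omega_i\ra}.
\]
If $\delta\equiv\beta^\vee$ modulo twice the coroot lattice, then $x$ is Pl\"ucker nonnegative. Its support $\{e,s_\beta\}$ is not an interval, so it is not totally nonnegative. The following choices work. In $B_3$ the root $\alpha_3$ is short, and in $D_4$ the root $\alpha_2$ is central.
\[
\begin{array}{c|c|c|c|c}
\text{type}&q&j&\ell(s_\beta)&\delta\text{ and }\beta^\vee\text{ modulo }2\\ \hline
G_2&s_1s_2&1&5&\alpha_2^\vee\\
B_3&s_2s_1s_3&2&7&\alpha_1^\vee+\alpha_3^\vee\\
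D_4&s_2s_1s_3s_4&2&9&\alpha_1^\vee+\alpha_3^\vee+\alpha_4^\vee
\end{array}
\]
Every connected Dynkin diagram not of type $A$ or $C$ contains one of these three.
\end{proof}

\section{Proof of Theorem~\ref{thm:trace}}\label{sec:proof}

We return to an arbitrary Coxeter group. The case $v=w$ is trivial, so fix $v<w$. We will construct the function $f_\mu$ near one line and then continue it to all of $V^*$. Concavity keeps the number of linear pieces finite, and Lemma~\ref{lem:shadow} lets us continue past any boundary point.

Write $V^*=E\oplus\R h$ and give $E$ a Euclidean metric. A point lies \textit{over} $\Omega\subseteq E$ if it belongs to $\Omega+\R h$. Call a height function \textit{admissible} if $\{v,w\}\subseteq\supp(\mu)\subseteq[v,w]$.

\begin{definition}
Let $\Omega\subseteq E$ be open. An admissible $\mu$ is \textbf{Bruhat over $\Omega$} if $\mu^\xi$ is a Bruhat interval for every $\xi$ over $\Omega$. A \textbf{solution over $\Omega$} is a function $f:\Omega+\R h\to\R$ with the following property: each point of $\Omega$ has a neighborhood over which $f=f_\mu$, for some $\mu$ that is Bruhat over that neighborhood.
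\end{definition}

For small $\eta$ we have $f_\mu(\xi+\eta)=f_\mu(\xi)+f_{\mu^\xi}(\eta)$. So the germ of $f_\mu$ at $\xi$ determines the polytope $P(\mu^\xi)$, and hence the cell $\mu^\xi$. A solution therefore has well-defined cells, and a well-defined trace at each $p\in\Omega$.

\begin{lemma}\label{lem:concave}
If $\Omega$ is convex, then every solution over $\Omega$ is the restriction of $f_\mu$ for a single $\mu$ that is Bruhat over $\Omega$.
\end{lemma}

\begin{proof}
A solution $f$ is locally concave, so it is concave on $\Omega+\R h$. Let $u$ belong to its cell at $\xi$. The affine function $\xi'\mapsto f(\xi)+\la\xi'-\xi,u\lambda\ra$ dominates $f$ near $\xi$, and hence on all of $\Omega+\R h$. So
\[
\mu(u):=f(\xi)-\la\xi,u\lambda\ra=\max_{\xi'\in\Omega+\R h}\big(f(\xi')-\la\xi',u\lambda\ra\big)
\]
does not depend on the choice of $\xi$. Put $\mu(u)=\infty$ if $u$ lies in no cell of $f$. Then $\mu$ is admissible and $f=f_\mu$ over $\Omega$. In particular, their cells over $\Omega$ agree.
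\end{proof}

Let $p\in E$, and let $C=(u_j;\tau_j)$ be a timed chain from $v$ to $w$. The intervals $[u_{j-1},u_j]$ are disjoint except that consecutive ones share an endpoint. So, up to a constant, there is a unique height function $\mu_{p,C}$ with support $\bigcup_j[u_{j-1},u_j]$ such that, for each $j$,
\begin{equation}\label{eq:model}
\mu_{p,C}(u)+\la p+\tau_jh,u\lambda\ra\quad\text{is constant on }[u_{j-1},u_j].
\end{equation}

\begin{lemma}\label{lem:local}
The function $\mu_{p,C}$ is Bruhat over a neighborhood of $p$, and $\tr_p(\mu_{p,C})=C$. Any solution with trace $C$ at $p$ differs from $f_{\mu_{p,C}}$ by a constant over a neighborhood of $p$.
\end{lemma}

\begin{proof}
Consider the affine functions $\tau\mapsto\mu_{p,C}(u)+\la p+\tau h,u\lambda\ra$. Those of $u_0,\ldots,u_k$ have strictly decreasing slopes by \eqref{eq:monotone}, and consecutive ones cross at $\tau_1<\cdots<\tau_k$. Their minimum therefore has exactly these breakpoints. For $u_{j-1}<u<u_j$, the function of $u$ passes through the corner at $\tau_j$ with a strictly intermediate slope, so it is larger than this minimum at all other times. Thus the cells over $p$ are the sets $\{u_j\}$ and $[u_{j-1},u_j]$, and the trace is $C$.

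Now let $\mu$ be any admissible function. We claim that, for $p'$ near $p$, every cell of $\mu$ over $p'$ is a face of a cell over $p$. By \eqref{eq:monotone}, there is $\Lambda$ such that, for all $p'$ in a bounded neighborhood of $p$, the cell at $p'+\tau h$ is $\{v\}$ for $\tau\leq-\Lambda$ and $\{w\}$ for $\tau\geq\Lambda$. The compact segment $p+[-\Lambda,\Lambda]h$ is covered by neighborhoods on which \eqref{eq:near} holds, and the claim follows.

Faces of intervals are intervals by Theorem~\ref{thm:edges}, so $\mu_{p,C}$ is Bruhat near $p$. If $\mu$ is Bruhat near $p$ with trace $C$, then it satisfies \eqref{eq:model}. So it differs from $\mu_{p,C}$ by a constant on $\bigcup_j[u_{j-1},u_j]$. By the claim, no other element lies in a cell of $\mu$ over a point near $p$. This gives the last statement.
\end{proof}

\begin{lemma}\label{lem:unique}
If $\Omega$ is connected and two solutions over $\Omega$ agree over a nonempty open subset, then they are equal.
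\end{lemma}

\begin{proof}
Let $A$ be the open set of points of $\Omega$ over a neighborhood of which the solutions agree. Let $p\in\Omega$ lie in the closure of $A$. By continuity, the solutions agree on $p+\R h$, so they have the same breakpoints there. Near any other point of this line, both are affine. They agree on an open set accumulating at that point, so they have the same gradient, and hence the same cell. Thus their traces at $p$ agree, and $p\in A$ by Lemma~\ref{lem:local}. So $A=\Omega$.
\end{proof}

The next lemma is the central step. We do not know in advance that the cells over a boundary point are intervals. We show instead that, seen from a generic direction inside the ball, they cannot be distinguished from intervals.

\begin{lemma}\label{lem:extend}
Let $f$ be a solution over an open ball $D\subset E$, and let $p\in\partial D$. Then there is an open ball $D_p$ centered at $p$, and a solution over $D_p$ which agrees with $f$ over $D\cap D_p$.
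\end{lemma}

\begin{proof}
Write $f=f_\mu$ as in Lemma~\ref{lem:concave}. Let $\tau_1<\cdots<\tau_k$ be the breakpoints of $\tau\mapsto f_\mu(p+\tau h)$, and put $X_j=\mu^{p+\tau_jh}$. Choose a generic $\eta\in E$ such that $p+\epsilon\eta\in D$ for all small $\epsilon>0$. By \eqref{eq:near}, for $\sigma$ in any bounded set and all sufficiently small $\epsilon>0$,
\begin{equation}\label{eq:window}
\mu^{\,p+\epsilon\eta+(\tau_j+\epsilon\sigma)h}=X_j^{\eta+\sigma h}.
\end{equation}
The left side is a cell over $D$, so every $X_j^{\eta+\sigma h}$ is an interval. By Theorem~\ref{thm:edges} and Lemma~\ref{lem:shadow}(b), there are $x_j\leq y_j$ with
\begin{equation}\label{eq:looks}
X_j^{\eta+\sigma h}=[x_j,y_j]^{\eta+\sigma h}\qquad\text{for all }\sigma .
\end{equation}
By \eqref{eq:far}, we have $\{x_j\}=(X_j^{-h})^\eta$ and $\{y_j\}=(X_j^{h})^\eta$. Both $X_j^h$ and $X_{j+1}^{-h}$ equal the cell of $\mu$ over $p$ between the times $\tau_j$ and $\tau_{j+1}$, so $y_j=x_{j+1}$. Since $\mu$ is admissible, $x_1=v$ and $y_k=w$. Since $\tau_j$ is a breakpoint, $x_j\neq y_j$. Therefore
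\[
C=(x_1<\cdots<x_k<y_k;\ \tau_1<\cdots<\tau_k)
\]
is a timed chain from $v$ to $w$. Let $\nu=\mu_{p,C}$, and let $D_p$ be a ball around $p$ over which $\nu$ is Bruhat.

Choose $\Lambda$ so that, for every $j$, the face in \eqref{eq:looks} is $\{x_j\}$ at $\sigma=-\Lambda$ and $\{y_j\}$ at $\sigma=\Lambda$. Equation \eqref{eq:window} also holds for $\nu$, with $[x_j,y_j]$ in place of $X_j$. Take $\epsilon$ small, and put $p'=p+\epsilon\eta\in D\cap D_p$. By \eqref{eq:looks}, $\mu$ and $\nu$ have the same cells over $p'$ during each of the time windows $|\tau-\tau_j|\leq\epsilon\Lambda$. The first window begins at $v$, the last ends at $w$, and each begins at the element where the previous one ends. A trace is a strictly increasing chain, so neither trace has a step outside the windows. Hence $\tr_{p'}(\mu)=\tr_{p'}(\nu)$.

By Lemma~\ref{lem:local}, after adding a constant to $\nu$ we have $f=f_\nu$ over a neighborhood of $p'$. By Lemma~\ref{lem:unique}, this equality holds over the convex set $D\cap D_p$.
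\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:trace}]
Every element of the support of a height function $\mu$ lies in some cell, by \eqref{eq:far}. So $f_\mu$ determines $\mu$. By Lemma~\ref{lem:concave} and Corollary~\ref{cor:cells}, the map $\mu\mapsto f_\mu$ identifies $\Dr^{>0}_{v,w}$ with the solutions over $E$, modulo constants. Adding a multiple of $h$ to $\xi$ only shifts the times, so we may assume that $\xi\in E$. Injectivity of $\tr_\xi$ now follows from Lemmas~\ref{lem:local} and~\ref{lem:unique}.

Let $C$ be a timed chain. By Lemma~\ref{lem:local}, there is a solution near $\xi$ with trace $C$. Let $R$ be the supremum of the radii of the balls around $\xi$ over which this germ extends. By Lemma~\ref{lem:unique}, the extensions agree, and give a solution $f$ over the open ball $D$ of radius $R$.

Suppose that $D\neq E$. Apply Lemma~\ref{lem:extend} at every $p\in\partial D$. If two of the balls $D_p$ and $D_q$ meet, then their intersection contains a point of the segment $[p,q]\subseteq\overline D$. Being open, it meets $D$. So the two solutions agree over $D_p\cap D_q$ by Lemma~\ref{lem:unique}. Together with $f$, these solutions glue to a solution over a neighborhood of $\overline D$. By compactness, that neighborhood contains a larger ball around $\xi$, which contradicts the definition of $R$. Hence $f$ is a solution over $E$ with trace $C$.
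\end{proof}

\end{document}
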